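\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\la}{\mathsf{a}}

\title{Cutoff for many cards on a sparse random digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fixed number $r$ of random permutations of $n$ points defines a sparse random digraph, and also a way of shuffling $n$ cards. A single card performs a random walk on the digraph, which exhibits cutoff. We follow $k$ cards at once. For every $\varepsilon>0$ and every $r\ge r_0(\varepsilon)$, we prove that their joint position exhibits cutoff for all $k\le n^{1-\varepsilon}$, at the time $k\ln n/h$, where $h$ is the entropy rate of the walk on the free group. The spectral estimates in the literature give this for $k\le n^{1/20-\varepsilon}$. The main step holds for every $r\ge2$: we determine the entropy of $k$ cards to leading order at all times when $k=o(n/\ln n)$, and the entropy of the whole deck up to time $o(n)$. The proof compares several environments that differ in a bounded number of arcs, and it applies long after the cards have explored the whole graph.
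\end{abstract}

\section{Introduction}

Fix $r\ge2$, and let the \emph{environment} $\sigma=(\sigma_1,\dots,\sigma_r)$ consist of independent uniform permutations of $[n]=\{1,\dots,n\}$. The arcs $p\to\sigma_c(p)$ form a digraph in which every in-degree and every out-degree equals $r$. We put $k$ cards on the vertices $1,\dots,k$. At each step we choose one of the permutations, or one of their inverses, and apply it to all the cards.

To be precise, let $\FF$ be the free group on the letters $\la_1,\dots,\la_r$. For $w\in\FF$, let $w^\sigma\in S_n$ be the permutation obtained by substituting $\sigma_c$ for $\la_c$. Words act from right to left. Fix a probability measure $\mu$ on $\{\id,\la_1^{\pm1},\dots,\la_r^{\pm1}\}$ with $\mu(\la_c)>0$ for every $c$. Let $g_1,g_2,\dots$ be i.i.d.\ with law $\mu$ and independent of $\sigma$, and set
\[
W_t:=g_t\cdots g_1,\qquad X_t:=\big(W_t^\sigma(1),\dots,W_t^\sigma(k)\big).
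\]
Given $\sigma$, the process $(X_t)$ is a Markov chain on the set $\Omega_k$ of $k$-tuples of distinct vertices. Its transition matrix $P_k$ preserves the uniform law $\pi_k$. We study the distance to equilibrium and the Shannon entropy,
\[
\cD_k(t):=\big\|\PP(X_t\in\cdot\mid\sigma)-\pi_k\big\|_{\textsc{tv}},\qquad
H_\sigma(k,t):=\Ent\big(\PP(X_t\in\cdot\mid\sigma)\big).
\]
Both are functions of the environment. By symmetry, their laws would be the same for any other deterministic initial tuple. We let $n\to\infty$ with $r$ and $\mu$ fixed, while $k$ and $t$ may depend on $n$. An event holds with high probability (w.h.p.) if its probability tends to $1$.

The relevant time scale is given by the entropy rate of the walk on the free group:
\[
h:=\lim_{t\to\infty}\frac{\Ent(W_t)}t>0,\qquad t_\star:=\frac{k\ln n}{h}.
\]
For the directed walk, in which $\mu$ is uniform on $\{\la_1,\dots,\la_r\}$, we have $h=\ln r$. For the simple random walk, we have $h=(1-\frac1r)\ln(2r-1)$. Our first result says that the cards mix as soon as the walk has produced enough entropy to fill $\Omega_k$.

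\begin{theorem}[Cutoff for $n^{1-\varepsilon}$ cards]\label{th:cutoff}
For every $\varepsilon\in(0,1)$ there is $r_0(\varepsilon)=O(\ln^2\frac2\varepsilon)$ with the following property. Let $r\ge r_0(\varepsilon)$, $1\le k\le n^{1-\varepsilon}$ and $t=\lambda t_\star+o(t_\star)$ with $\lambda\ge0$ fixed. Then
\[
\lambda<1\ \Longrightarrow\ \cD_k(t)\xrightarrow[n\to\infty]{\PP}1,
\qquad\qquad
\lambda>1\ \Longrightarrow\ \cD_k(t)\xrightarrow[n\to\infty]{\PP}0.
\]
\end{theorem}

Cutoff for a single card is proved by revealing the graph along the trajectory. This works because the trajectory is short compared with the size of the graph. By time $t_\star$, however, $k$ cards have made about $k^2\ln n$ steps in total. When $k\gg\sqrt n$, this far exceeds the number of arcs, and there is no unused randomness left in the environment. Our second result shows that the entropy is nevertheless as large as it could be. It needs only two permutations.

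\begin{theorem}[No entropy is lost]\label{th:entropy}
Let $r\ge2$ and $1\le k\le n$. Assume that $t\to\infty$ and that $\min(t,k\ln n)=o(n)$. Then
\[
\frac{H_\sigma(k,t)}{\min(ht,\,k\ln n)}\xrightarrow[n\to\infty]{\PP}1.
\]
\end{theorem}

The case $k=n$ is allowed. Thus the walk on the Cayley graph of $S_n$ with two random generators gains entropy at the same rate as on the free group, up to any time $o(n)$. In particular, the $2^t$ positive words of length $t$ take $2^{t-o(t)}$ distinct values w.h.p.\ whenever $1\ll t\ll n$.

Theorem \ref{th:entropy} reduces cutoff to expansion, for any number of generators. Let $\|\cdot\|_0$ denote the $\ell^2$ operator norm on functions with zero mean.

\begin{theorem}[Expansion implies cutoff]\label{th:reduction}
Let $r\ge2$ and $k=o(n/\ln n)$. Assume that there are constants $N\ge1$ and $\kappa>0$ such that $\|P_k^N\|_0\le1-\kappa$ w.h.p. Then the conclusion of Theorem \ref{th:cutoff} holds.
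\end{theorem}

\begin{remark}[Optimal routing]
Apply Theorem \ref{th:cutoff} to the directed walk. W.h.p., all but a vanishing fraction of the tuples in $\Omega_k$ can be reached from $(1,\dots,k)$ by a positive word of length $(1+o(1))k\log_rn$. Counting words shows that this length is optimal.
\end{remark}

\begin{remark}[What is not proved]
We do not obtain cutoff for the whole deck. The initial tuple is fixed, or equivalently typical, and we do not treat the worst one. The number of generators in Theorem \ref{th:cutoff} depends on $\varepsilon$. This dependence comes only from the spectral gap estimate used to check the hypothesis of Theorem \ref{th:reduction}.
\end{remark}

\section{Related work}

The cutoff phenomenon was identified in the study of card shuffling \cite{AD}. Lubetzky and Sly \cite{LS} established it on random regular graphs. Bordenave, Caputo and Salez \cite{BCS} established it on sparse random digraphs with prescribed degrees, and showed that the mixing time is governed by the typical weight of a trajectory. The case $k=1$ of Theorem \ref{th:cutoff} is the counterpart of these results for the permutation model. General step distributions were treated by Bordenave and Lacoin \cite{BL}, who identified the role of $h$.

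Results on several cards have come from spectral estimates. For fixed $k$, a uniform spectral gap was proved in \cite{FJRST}. Strong convergence to the regular representation of $\FF$ was proved in \cite{BC} for $k\le2$, and in \cite{CGTV} for every fixed $k$. The work closest to ours is that of Cassidy \cite{Ca}, who obtains strong convergence for $k\le n^{1/20-\varepsilon}$. By the methods of \cite{LP,BL}, this gives cutoff in the same range, for every $r\ge2$ and from the worst initial tuple. Our argument does not locate the edge of the spectrum. It obtains the constant in $t_\star$ from an entropy inequality, and this is why it reaches larger $k$.

When $k=n$ the state space is a random Cayley graph of $S_n$, whose expansion is the subject of \cite[Problem 2.28]{Lu}. Explicit bounded generating sets that expand were constructed by Kassabov \cite{Ka}. For two random generators, Helfgott, Seress and Zuk \cite{HSZ} bound the mixing time by $n^3(\ln n)^{O(1)}$, and Eberhard \cite{Eb} shows that the girth is at least of order $n^{1/3}$. With at least a constant times $\ln n!$ random generators, expansion follows from \cite{AR}, and cutoff is covered by Zhu's solution of the Aldous--Diaconis conjecture \cite{Zh}.

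We use several known ideas. Revealing permutations along trajectories goes back to Broder and Shamir \cite{BS}, and Lemma \ref{lm:closed} is a version with constants of the argument in \cite{Eb}. Lemma \ref{lm:few} is a truncated second moment computation in the spirit of \cite{LS,BCS}. The interpretation of entropy increments as mutual information is from \cite{KV}. The use of several switchings in Section \ref{sec:trade} resembles the use of seeds in randomness extraction \cite{NZ}. Lemma \ref{lm:double} plays the role of the flattening step of Bourgain and Gamburd \cite{BG}. Finally, passing from an entropy estimate to total variation by means of a spectral gap is done in \cite{EV,Sa}.

\section{Proof outline and main ingredients}

\subsection{Conventions and quoted results}\label{sec:quoted}

We write $\Ent(\cdot\mid\cdot)$ and $\Inf(\cdot\,;\cdot\mid\cdot)$ for conditional entropy and conditional mutual information. Fano's inequality will be used in the following form. If $X,Y$ take values in $[n]$ with $n\ge3$, and $\PP(X\ne Y)\le p$ with $\frac1n\le p\le\frac12$, then
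\begin{equation}\label{eq:fano}
\Ent(X\mid Y)\le p\ln\frac ep+p\ln n\le3p\ln n.
\end{equation}

The reduced length of $w\in\FF$ is $|w|$, and $\fix(g)$ is the number of fixed points of $g\in S_n$. An irreducible unitary representation $\rho$ of $S_n$ has dimension $d=d_\rho$ and character $\chi=\chi_\rho$. We use the following four results.

\begin{enumerate}
\item[(Q1)] \cite{De,KV} Almost surely, $-\frac1t\ln\mu^{*t}(W_t)\to h$.
\item[(Q2)] \cite{BC} For each fixed $z\in\mathbb C[\FF]$, the norm of $z^\sigma$ on the functions on $[n]$ with zero mean converges in probability to the norm of $z$ on $\ell^2(\FF)$.
\item[(Q3)] \cite{LaS} Uniformly in $g$ and $\rho$, we have $|\chi(g)|\le d^{\frac12+\frac{\ln f}{2\ln n}+o(1)}$, where $f=\max(\fix(g),1)$. Hence, for fixed $\eta>0$ and large $n$, the condition $\fix(g)\le n^{1-\eta}$ implies $|\chi(g)|/d\le d^{-\eta/3}$.
\item[(Q4)] \cite{LiS} For each fixed $\eta>0$, we have $\sum_{\rho:\,d_\rho>1}d_\rho^{-\eta}\to0$.
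\end{enumerate}

The norm of $\mu^{*2}$ on $\ell^2(\FF)$ is less than $1$. Otherwise there would be unit vectors almost invariant under $g^{-1}g'$ for all $g,g'$ in the support of $\mu^{*2}$. These elements include $\la_2^{-1}\la_1$ and $\la_1^{-1}(\la_2^{-1}\la_1)\la_1$, which generate a non-amenable group. It follows that $h>0$ and that $|W_t|\to\infty$ in probability. By (Q2), there are also constants $C$ and $\varrho<1$ such that w.h.p.
\begin{equation}\label{eq:onecard}
\|P_1^N\|_0\le C\varrho^N\qquad\text{for all }N\ge0.
\end{equation}

\subsection{Revealing the environment along trajectories}

A sequence of letters and a starting vertex determine a \emph{trajectory}. Each of its steps follows an arc, forwards or backwards. We may reveal the values of the permutations only when a step needs them. A step is \emph{fresh} if its arc has not been revealed before. If at most $M$ arcs have been revealed, a fresh step lands uniformly in a set of at least $n-M$ vertices.

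Consider an expression
\[
u=\pi_m\xi_m\pi_{m-1}\cdots\pi_1\xi_1\pi_0,\qquad m\ge1,
\]
where the $\pi_i$ are deterministic permutations and the $\xi_i$ are among the symbols $\sigma_c^{\pm1}$. We call a vertex $y$ \emph{taut} if, whenever $\xi_{i+1}$ is the inverse symbol of $\xi_i$, the permutation $\pi_i$ moves the vertex $\xi_i\pi_{i-1}\cdots\xi_1\pi_0(y)$. For a reduced word without constants, every vertex is taut.

\begin{lemma}[Closed trajectories are rare]\label{lm:closed}
Let $Z$ be the number of taut fixed points of $u$. For every integer $q\ge1$,
\[
\EE\big[(Z/n)^q\big]\le(3qm^2/n)^q,\qquad\text{and so}\qquad\PP(Z\ge6qm^2)\le2^{-q}.
\]
\end{lemma}

\begin{proof}
We may assume that $qm\le n/2$. Choose $q$ independent uniform vertices and reveal their trajectories one after the other. It suffices to show that, given the earlier trajectories, the next vertex $y$ is a taut fixed point with probability at most $3qm^2/n$.

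The first step fails to be fresh with probability at most $qm/n$. Suppose that step $i$ is fresh and lands at $p$, which is uniform in a set of at least $n/2$ vertices. If $i<m$, then step $i+1$ is fresh unless one of two things happens. Either $\pi_i(p)$ lies in a set of at most $qm$ vertices determined before $p$ was drawn, or $\xi_{i+1}=\xi_i^{-1}$ and $\pi_i(p)=p$. The first event has probability at most $2qm/n$, and the second violates tautness. If $i=m$, then $\pi_m(p)=y$ has probability at most $2/n$. The total is at most $(qm+2qm(m-1)+2)/n\le3qm^2/n$.
\end{proof}

\subsection{Trading time for cards}

Set $H(k,t):=\EE H_\sigma(k,t)=\Ent(X_t\mid\sigma)$. Relabelling the vertices preserves the law of $\sigma$. Hence $H(k+1,t)-H(k,t)$ is the conditional entropy of any one card given $\sigma$ and any $k$ other cards. This increment is therefore non-negative and non-increasing in $k$.

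Given $\sigma$ and the last $s$ steps, $X_t$ is a bijective image of $X_{t-s}$. Therefore
\begin{equation}\label{eq:info}
H(k,t)-H(k,t-s)=\Inf(g_{t-s+1},\dots,g_t\,;X_t\mid\sigma).
\end{equation}
In particular $H(k,t)$ is non-decreasing in $t$. The central estimate of the paper says that the increments in $k$ and in $t$ cannot both be small.

\begin{proposition}[Trading time for cards]\label{pr:trade}
Fix an integer $j\ge2$, and set $\ell:=\lceil\sqrt{\ln n}\rceil$ and $L:=\lceil j\ln n/h\rceil$. Let $T=o(n)$. Uniformly over integers $m\ge1$, $1\le k<n$ and $t$ satisfying $s:=m(\ell+L)\le t\le T$,
\[
mj\big[H(k+1,t)-H(k,t)\big]+\big[H(k,t)-H(k,t-s)\big]
\ \ge\ \Big(1-\frac1j-o(1)\Big)mj\ln n-6j\,\frac{kt}{n}\ln n.
\]
\end{proposition}

Here is the idea. Suppose that the final positions of $k$ cards say little about the last steps, but determine the final position of any further card. Redirect one arc, and watch a card that crosses it near the end of the walk. The new environment has the same law as the old one, so the destination of this card is again determined by the $k$ cards. Since $t=o(n)$, almost none of those $k$ cards notice the change. Doing this in $j$ different ways gives $j$ destinations, all determined by nearly the same data. But these destinations are the images of $j$ independent vertices under the last steps, so they carry a lot of information about those steps. This is a contradiction.

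Section \ref{sec:few} treats a bounded number of cards. Section \ref{sec:trade} proves Proposition \ref{pr:trade}, and Section \ref{sec:entropy} deduces Theorem \ref{th:entropy}.

\subsection{A spectral gap}

To pass from entropy to total variation we need some spectral gap, and its value does not matter. In a unitary representation $\rho$ of $S_n$, define
\[
\Delta_r:=\sum_{c=1}^r\big(1-\rho(\sigma_c)\big)^*\big(1-\rho(\sigma_c)\big),\qquad0\le\Delta_r\le4r.
\]

\begin{proposition}[Gap in dimension up to $\exp(n^\alpha)$]\label{pr:gap}
For every $\alpha\in(0,1)$ there are $r=O(\ln^2\frac2{1-\alpha})$ and $\gamma>0$ such that w.h.p., $\Delta_r\ge\gamma$ in every irreducible representation with $1<d\le\exp(n^\alpha)$.
\end{proposition}

We prove this in Section \ref{sec:gap} by adding generators one at a time. Theorems \ref{th:cutoff} and \ref{th:reduction} are then deduced in Section \ref{sec:cutoff}.

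\section{A bounded number of cards}\label{sec:few}

\begin{lemma}\label{lm:few}
If $j$ is fixed, $t\to\infty$ and $t=O(\ln n)$, then $H(j,t)\ge(1-o(1))\min(ht,j\ln n)$.
\end{lemma}

\begin{proof}
Call a reduced word $w$ \emph{simple} if the trajectories of $1,\dots,j$ along $w$ visit $j(|w|+1)$ distinct vertices. While revealing them, every step is fresh until some step lands on a starting vertex or on a vertex already seen. Hence a given word with $|w|\le t$ is simple with probability $1-O(t^2/n)$.

We claim that for $w\ne w'$ of length at most $t$,
\begin{equation}\label{eq:pair}
\PP\big(w,w'\text{ are simple and }w^\sigma(i)=w'^\sigma(i)\text{ for all }i\le j\big)\le(n-2jt)^{-j}.
\end{equation}
Delete the longest common segment that the two words apply last. If one word becomes empty, the event is impossible. Otherwise their last letters differ. Reveal the trajectories along $w$, and then those along $w'$. On the event in question, the vertex $w^\sigma(i)$ is incident to only one arc of the first family. The $i$-th trajectory along $w'$ must arrive there by a different letter, hence by a different arc. Since $w'$ is simple, it has not used that arc before. So each of the $j$ last steps is fresh and lands on a prescribed vertex, which proves \eqref{eq:pair}.

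Fix $\delta\in(0,h)$. Let $p$ be the law of $X_t$ given $\sigma$. Let $\nu\le p$ be the part of it that comes from simple words with $\mu^{*t}(w)\le e^{-(h-\delta)t}$. By (Q1) and \eqref{eq:pair},
\[
\EE\,\nu(\Omega_j)\to1,\qquad\EE\sum_y\nu(y)^2\le\beta:=e^{-(h-\delta)t}+(n-2jt)^{-j}.
\]
The set $A=\{y:p(y)>t\beta\}$ has at most $1/(t\beta)$ elements. By the Cauchy--Schwarz inequality, $\EE\,\nu(A)\le t^{-1/2}$, and so $\EE\,p(A)\to0$. Hence $H(j,t)\ge(1-o(1))\ln\frac1{t\beta}$. We conclude by letting $\delta\to0$.
\end{proof}

\section{Proof of Proposition \ref{pr:trade}}\label{sec:trade}

\subsection{Switched environments}

Let $x_c$ and $x_c^b$, for $c\in[r]$ and $b\in[j]$, be uniform vertices, independent of each other and of everything else. For $b\in[j]$, define an environment $\sigma^b$ by composing with transpositions:
\[
\sigma^b_c:=\sigma_c\circ(x_c\ x_c^b),\qquad c\in[r].
\]
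Set $\sigma^0:=\sigma$, and let $\cE$ denote the collection formed by $\sigma$ and all these vertices. For fixed values of the vertices, the map $\sigma\mapsto\sigma^b$ is a bijection. Hence $\sigma^b$ is uniform and independent of the vertices $x_c,x_c^b$.

We say that the arcs of $\sigma_c$ leaving $x_c$ and $x_c^b$ are \emph{$b$-marked}. A trajectory in $\sigma$ that uses no $b$-marked arc is also a trajectory in $\sigma^b$.

For $0\le b\le j$, let $Z^b$ be the tuple of final positions of the cards $1,\dots,k$ under $W_t^{\sigma^b}$. The trajectory of a given card in $\sigma$ uses a $b$-marked arc with probability at most $2t/n$. Applying \eqref{eq:fano} to each card gives
\begin{equation}\label{eq:Z}
\Ent(Z^1,\dots,Z^j\mid Z^0)\le6j\,\frac{kt}n\ln n.
\end{equation}

\subsection{Cards that cross a switched arc}

Divide the last $s$ steps into $m$ consecutive periods. Each period consists of a \emph{link} of $\ell$ steps followed by a \emph{block} of $L$ steps. For the $i$-th period, write
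\[
W_t=W_i^+B_i\Lambda_iW_i^-.
\]
Here $\Lambda_i$ and $B_i$ are the products of the steps in the link and in the block. The factors $W_i^-$ and $W_i^+$ are the products of the earlier and of the later steps.

If $\Lambda_i\ne\id$, write its reduced form as $v_i\xi_iu_i$, where $\xi_i$ is a middle letter chosen by a fixed rule. Thus $|u_i|,|v_i|\ge|\Lambda_i|/2-1$. Define an entry vertex $p_i$ and exit vertices $z_i^b$ by
\[
(p_i,z_i^b):=\begin{cases}\big(x_c,\ \sigma_c(x_c^b)\big)&\text{if }\xi_i=\la_c,\\ \big(\sigma_c(x_c),\ x_c^b\big)&\text{if }\xi_i=\la_c^{-1}.\end{cases}
\]
In both cases $\xi_i^{\sigma^b}(p_i)=z_i^b$. If $\Lambda_i=\id$, we set $u_i=v_i=\xi_i=\id$ and $(p_i,z_i^b)=(x_1,x_1^b)$.

We now single out the card that sits at $p_i$ just before the letter $\xi_i$, and record its destination:
\begin{equation}\label{eq:yR}
y_i^b:=\big((u_iW_i^-)^{\sigma^b}\big)^{-1}(p_i),\qquad
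R_i^b:=W_t^{\sigma^b}(y_i^b)=(W_i^+B_iv_i\xi_i)^{\sigma^b}(p_i).
\end{equation}
These definitions make sense for $0\le b\le j$.

\begin{lemma}[The switching is met only once]\label{lm:once}
Uniformly in $i\in[m]$ and $b\in[j]$, with probability $1-o(1)$,
\[
y_i^b=y_i^0\qquad\text{and}\qquad(B_iv_i\xi_i)^{\sigma^b}(p_i)=(B_iv_i)^\sigma(z_i^b).
\]
\end{lemma}

\begin{proof}
We drop the index $i$. We may assume that \eqref{eq:onecard} holds, and that $\Lambda\ne\id$, so that $\xi=\la_c^{\pm1}$. Consider the trajectory in $\sigma$ that starts at $p$, follows $u^{-1}$, and then undoes the earlier steps one by one. The first identity holds if this trajectory uses no $b$-marked arc.

The trajectory is a function of $\sigma$, of the steps and of $x_c$. The other vertices $x_{c'}$ and $x_{c'}^b$ are independent of these. So the probability of using a $b$-marked arc other than the arc of $\sigma_c$ leaving $x_c$ is at most $2t/n$.

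That last arc has endpoints $p$ and $\xi^\sigma(p)$. We bound the probability that the trajectory is at one of them after a positive number of steps. Note that $p$ is uniform given $\sigma$ and the steps. The positions to consider have the form $w^\sigma(p)$, where $w$ is of one of two kinds. Either $w$ is a non-empty first-applied segment of $u^{-1}$, or $w=V_Nu^{-1}$, where $V_N$ is the product of the first $N$ inverted steps before the link.

If $w$ is of the first kind, then $w\notin\{\id,\xi\}$ because $\xi u$ is reduced. If $w=V_Nu^{-1}$ with $N<|u|-1$, then $|w|\ge2$, so again $w\notin\{\id,\xi\}$. These cases involve $O(\ell)$ words, each of length $O(\ell)$. By Lemma \ref{lm:closed} with $q=1$, their total contribution is $O(\ell^3/n)$.

Now let $N\ge|u|-1$ and $g\in\{\id,\xi\}$. Given $\sigma$ and $\Lambda$, the probability that $(V_Nu^{-1})^\sigma(p)=g^\sigma(p)$ is $\frac1n$ times the trace of the product of $P_1^N$ and a permutation matrix. It is therefore at most $\frac1n+\|P_1^N\|_0$. By \eqref{eq:onecard}, the sum over $N\le t$ and over $g$ is $O(t/n+\varrho^{|u|})$.

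Since $t\le T=o(n)$ and $|\Lambda|\to\infty$ in probability, the first identity fails with probability $o(1)$.

For the second identity, recall that $\xi^{\sigma^b}(p)=z^b$. Consider the trajectory in $\sigma$ that starts at $z^b$, follows $v$, and then follows the steps of the block. It is a function of $\sigma$, of the steps and of $x_c^b$. The same argument applies to it. The exceptional arc is now the arc of $\sigma_c$ leaving $x_c^b$, whose endpoints are $z^b$ and $(\xi^{-1})^\sigma(z^b)$, and we use the fact that $v\xi$ is reduced.
\end{proof}

\subsection{Counting entropy}

Let $Z=(Z^b)_{b\in[j]}$, $Y=(y_i^b)_{i\in[m],b\in[j]}$ and $R=(R_i^b)_{i\in[m],b\in[j]}$. By the chain rule,
\begin{equation}\label{eq:chain}
\Ent(R\mid\cE)\ \le\ \Ent(R\mid\cE,Z,Y)+\Inf(R\,;Z^0\mid\cE)+\Ent(Z\mid Z^0)+\Ent(Y).
\end{equation}
The third term on the right was bounded in \eqref{eq:Z}. We estimate the other four terms in turn.

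\paragraph{The destinations given the $k$ cards.}
The vertex $p_i$ equals $x_c$ or $\sigma_c^b(x_c^b)$, for an index $c$ determined by the steps. So it is uniform given $\sigma^b$ and the steps. The same is then true of $y_i^b$. Thus $R_i^b$ is the final position of an independent uniform card in the uniform environment $\sigma^b$. It follows that
\[
\Ent(R_i^b\mid\sigma^b,Z^b,y_i^b)=\Big(1-\frac kn\Big)\big[H(k+1,t)-H(k,t)\big].
\]
Since $\sigma^b$ is a function of $\cE$, subadditivity gives
\begin{equation}\label{eq:a}
\Ent(R\mid\cE,Z,Y)\le mj\big[H(k+1,t)-H(k,t)\big].
\end{equation}

\paragraph{The information carried by $Z^0$.}
By the last expression in \eqref{eq:yR}, $R$ is a function of $\cE$ and of the last $s$ steps. The vertices $x_c,x_c^b$ are independent of $\sigma$ and of the steps. Hence \eqref{eq:info} gives
\begin{equation}\label{eq:b}
\Inf(R\,;Z^0\mid\cE)\le H(k,t)-H(k,t-s).
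\end{equation}

\paragraph{The names of the cards.}
By Lemma \ref{lm:once} and \eqref{eq:fano},
\begin{equation}\label{eq:c}
\Ent(Y)\le\sum_{i=1}^m\Big(\Ent(y_i^0)+\sum_{b=1}^j\Ent(y_i^b\mid y_i^0)\Big)\le m\ln n+o(mj\ln n).
\end{equation}
This is the reason for using $j$ environments: one name is shared by $j$ destinations.

\paragraph{The entropy of the destinations.}
Let $\cE_i$ consist of $\cE$, of $\Lambda_i$, and of all the steps after the $i$-th period. For $i'>i$, the variables $R_{i'}^b$ are functions of $\cE_i$. The chain rule, applied in decreasing order of $i$, gives
\[
\Ent(R\mid\cE)\ge\sum_{i=1}^m\Ent(R_i^1,\dots,R_i^j\mid\cE_i).
\]
Given $\cE_i$, the variable $R_i^b$ is a bijective image of $(B_iv_i\xi_i)^{\sigma^b}(p_i)$. By Lemma \ref{lm:once} and \eqref{eq:fano}, we may replace the latter by $B_i^\sigma(v_i^\sigma(z_i^b))$, for all $b$, at the cost of $o(\ln n)$ in entropy.

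The tuple $(v_i^\sigma(z_i^b))_{b\in[j]}$ is a function of $\cE_i$. It is uniform on $[n]^j$ and independent of $\sigma$, and its entries are distinct with probability $1-o(1)$. The block $B_i$ is independent of $\cE_i$ and has the law of $W_L$. Hence the $i$-th term in the sum is at least $(1-o(1))H(j,L)-o(\ln n)$. By Lemma \ref{lm:few} and the choice of $L$,
\begin{equation}\label{eq:d}
\Ent(R\mid\cE)\ge(1-o(1))\,mj\ln n.
\end{equation}

Inserting \eqref{eq:Z} and \eqref{eq:a}--\eqref{eq:d} into \eqref{eq:chain} proves Proposition \ref{pr:trade}.\qed

\section{Proof of Theorem \ref{th:entropy}}\label{sec:entropy}

For every environment,
\[
H_\sigma(k,t)\le\min\big(\Ent(W_t),k\ln n\big)=(1+o(1))K\ln n,\qquad\text{where }K:=\min\Big(k,\frac{ht}{\ln n}\Big).
\]
It is therefore enough to prove the matching lower bound in expectation:
\begin{equation}\label{eq:goal}
H(k,t)\ge(1-o(1))K\ln n.
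\end{equation}
By passing to subsequences, we may assume that $K$ is bounded or that $K\to\infty$. If $K\le J$ for a fixed integer $J$, then \eqref{eq:goal} follows by monotonicity from Lemma \ref{lm:few}, applied with $\min(k,J)$ cards at time $\min(t,\lceil J\ln n/h\rceil)$.

Assume now that $K\to\infty$. Fix integers $j,N\ge2$ and a number $\delta\in(0,1)$. With $\ell$ and $L$ as in Proposition \ref{pr:trade}, set
\[
m:=\Big\lfloor\frac{(1-\delta)K}{Nj}\Big\rfloor,\qquad q:=mj,\qquad s:=m(\ell+L).
\]
For large $n$ we have $Nq\le k$ and $Ns\le t$. Moreover $Ns=O(K\ln n)=o(n)$. For integers $0\le u,v\le N$, define
\[
\varphi(u,v):=\frac{H(uq,vs)}{q\ln n}.
\]
This function vanishes when $u=0$ or $v=0$.

Let $u,v\ge1$, and apply Proposition \ref{pr:trade} to $uq$ cards at time $vs$. Its last term is $o(q\ln n)$. Since the increments in $k$ are non-increasing, its first term is at most $H(uq,vs)-H((u-1)q,vs)$. We obtain
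\begin{equation}\label{eq:rec}
\varphi(u,v)\ge\frac{\varphi(u-1,v)+\varphi(u,v-1)}2+\frac\theta2,\qquad\text{where }\theta=1-\frac1j-o(1).
\end{equation}

We compare $\varphi$ with an explicit function. Let $f(u,v)=\sqrt{(u-v)^2+u+v}$. The average of $f(u-1,v)^2$ and $f(u,v-1)^2$ equals $f(u,v)^2$. So the average of $f(u-1,v)$ and $f(u,v-1)$ is at most $f(u,v)$. Consequently the function
\[
\psi(u,v):=\frac\theta2\big(u+v-f(u,v)\big)
\]
satisfies the reverse of inequality \eqref{eq:rec}. It is non-positive when $u=0$ or $v=0$. Induction on $u+v$ gives $\varphi\ge\psi$. Evaluating at $(N,N)$, we find
\[
H(k,t)\ge H(Nq,Ns)\ge\Big(1-\frac1j-o(1)\Big)\Big(1-\frac1{\sqrt{2N}}\Big)(1-\delta)K\ln n.
\]
Since $j$, $N$ and $\delta$ are arbitrary, \eqref{eq:goal} follows.\qed

\section{Proof of Proposition \ref{pr:gap}}\label{sec:gap}

In this section $\sigma_1,\sigma_2,\dots$ is an infinite sequence of independent uniform permutations, and all representations $\rho$ are irreducible with $d>1$. Let $N_\rho(r,\gamma)$ be the proportion of the eigenvalues of $\Delta_r$ that lie in $[0,\gamma]$. We always take $\gamma\le1$.

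\subsection{Adding one generator}

Let $Q$ be the spectral projection of $\Delta_r$ on $[0,\gamma]$. Set $U=\rho(\sigma_{r+1})$ and $Q'=UQU^*$. Let $E$ be the spectral subspace of $\Delta_{r+1}$ for $[0,\gamma/100]$. Every $u\in E$ satisfies
\[
\langle u,\Delta_ru\rangle+\|u-Uu\|^2\le\frac\gamma{100}\|u\|^2.
\]
So $\|(1-Q)u\|$ and $\|u-U^*u\|$ are both at most $\|u\|/10$. This implies
\begin{equation}\label{eq:E}
\|(1-Q)u\|\le\frac{\|u\|}4\quad\text{and}\quad\|(1-Q')u\|\le\frac{\|u\|}4\qquad\text{for all }u\in E.
\end{equation}

\begin{lemma}[From few small eigenvalues to none]\label{lm:double}
Fix $r$, $\gamma$ and $\eta\in(0,1)$, and let $\mathcal R$ be a deterministic family of representations. Assume that w.h.p.\ $N_\rho(r,\gamma)\le d^{-\eta}$ for all $\rho\in\mathcal R$. Then there are constants $r'=r+O(\ln\frac2\eta)$ and $\gamma'>0$ such that w.h.p.\ $N_\rho(r',\gamma')=0$ for all $\rho\in\mathcal R$.
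\end{lemma}

\begin{proof}
By \eqref{eq:E}, we have $\|QQ'u\|\ge\|u\|/2$ on $E$. Hence $\dim E\le4\|QQ'\|_{\textsc{hs}}^2=4\tr(QQ')$. By Schur's lemma, the average of $Q'$ over $\sigma_{r+1}$ is the scalar $\tr(Q)/d$. Therefore
\[
\EE\big[N_\rho(r+1,\gamma/100)\mid\sigma_1,\dots,\sigma_r\big]\le4N_\rho(r,\gamma)^2.
\]
By Markov's inequality and (Q4), w.h.p.\ $N_\rho(r+1,\gamma/100)\le d^{-3\eta/2}$ for all $\rho\in\mathcal R$. After $O(\ln\frac2\eta)$ repetitions the exponent exceeds $1$. A proportion smaller than $1/d$ is zero.
\end{proof}

\subsection{The case $\alpha=1/10$}

Let $d\le\exp(n^{1/10})$ and $T=\lceil\ln d\rceil$, so that $T\le2\ln d$. The operator $M=1-\Delta_2/8$ is positive semi-definite and describes the lazy simple random walk on two generators. By Kesten's theorem \cite{Ke}, the corresponding walk on the free group is at $\id$ at time $T$ with probability at most
\[
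\Big(\frac12+\frac{\sqrt3}4\Big)^T\le d^{-1/15}.
\]

Let $w\ne\id$ have length at most $T$. Lemma \ref{lm:closed} with $q=2T$ shows that $\fix(w^\sigma)<12T^3\le\sqrt n$, except with probability at most $1/d$. By (Q3), we get $\EE|\chi(w^\sigma)|/d\le d^{-1/6}+d^{-1}$. Altogether, $\EE\tr(M^T)/d\le3d^{-1/15}$.

Taking $\gamma=1/15$, we deduce that
\[
\EE N_\rho(2,\gamma)\le(1-\gamma/8)^{-T}\cdot3d^{-1/15}\le3d^{-1/30}.
\]
By Markov's inequality and (Q4), w.h.p.\ $N_\rho(2,\gamma)\le d^{-1/60}$ for all these representations. Lemma \ref{lm:double} now proves the proposition for $\alpha=1/10$.

\subsection{A lemma on Hermitian matrices}

In the induction step we shall discard a small part of a positive operator, and the remainder need not be positive. The next lemma shows that this does no harm.

\begin{lemma}\label{lm:pencil}
Let $Q,Q'$ be orthogonal projections on $\mathbb C^d$, and let $E$ be a subspace satisfying \eqref{eq:E}. Let $A,B$ be Hermitian matrices with $A\ge\theta Q-\delta$ and $B\ge\theta Q'-\delta$, where $\theta>0$ and $0\le\delta\le\theta/8$. Then for every integer $K\ge1$,
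\[
\|(AB)^K\|_{\textsc{hs}}^2\ge(\theta/2)^{4K}\dim E.
\]
\end{lemma}

\begin{proof}
For real $z$, consider the Hermitian matrix
\[
G(z)=\begin{pmatrix}A&z\\z&B\end{pmatrix}.
\]
Let $x\in\mathbb C^d$ and $u\in E$. By \eqref{eq:E},
\[
\|Q(x+u)\|^2+\|Q'(x-u)\|^2\ge2\|x\|^2+2\|u\|^2-2\Big(\|x\|+\frac{\|u\|}4\Big)^2\ge\frac{11}8\|u\|^2-\frac12\|x\|^2.
\]
Also $\operatorname{Re}\langle x+u,x-u\rangle=\|x\|^2-\|u\|^2$. So the quadratic form of $G(\theta/2)$ at the vector $(x+u,x-u)$ is at least
\[
\Big(\frac\theta2-2\delta\Big)\|x\|^2+\Big(\frac{3\theta}8-2\delta\Big)\|u\|^2.
\]
Hence $G(\theta/2)$ has at least $d+\dim E$ positive eigenvalues. For large $z$, the matrix $G(z)$ has $d$ positive and $d$ negative eigenvalues. By continuity of the ordered eigenvalues,
\[
\sum_{z>\theta/2}\dim\ker G(z)\ge\dim E.
\]
For $z>0$, the kernel of $G(z)$ consists of the vectors $(-By/z,y)$ with $ABy=z^2y$. Thus $AB$ has at least $\dim E$ real eigenvalues larger than $\theta^2/4$, counted with multiplicity. The squared Hilbert--Schmidt norm of a matrix is at least the sum of the squared moduli of its eigenvalues, and the lemma follows.
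\end{proof}

\subsection{The induction step}

Assume that the proposition holds for some $\alpha\in[\frac1{10},1)$, with $r$ generators and gap $\gamma_0\le1$. Set $c=(1-\alpha)/10$. We prove it for $\alpha+c$, using $O(\ln\frac1c)$ more generators. Condition on $\sigma_1,\dots,\sigma_r$, assuming that they have the stated gap. We need only consider representations with
\[
n^\alpha<\ln d\le n^{\alpha+c}.
\]

\paragraph{Long words in the old generators.}
Let $T=\lceil4rn^\alpha/\gamma_0\rceil$ and $k_0=\lfloor n^\alpha/\ln n\rfloor$. Let $\nu$ be the law on $S_n$, at time $T$, of the lazy walk with operator $1-\Delta_r/(4r)$.

The functions on $\Omega_{k_0}$ with zero mean split into irreducible representations of dimension at most $n^{k_0}\le\exp(n^\alpha)$. None is trivial, since the action is transitive. None is the sign representation, since the stabilizer of a tuple contains a transposition. So $\nu$ acts on these functions with norm at most $e^{-n^\alpha}\le n^{-k_0}$. A sample from $\nu$ therefore sends any given tuple to any other with probability at most $2/|\Omega_{k_0}|$.

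Say that two permutations are \emph{close} if they agree on at least $2k_0$ points. They then agree on at least $k_0^{k_0}$ tuples. Consequently, for every $g\in S_n$ and large $n$,
\begin{equation}\label{eq:close}
\nu\{\pi:\pi\text{ is close to }g\}\le2k_0^{-k_0}\le\delta:=\exp(-\alpha n^\alpha/2).
\end{equation}

\paragraph{A lower bound.}
Let $\gamma=c\gamma_0/100$, and define $Q,Q',U,E$ as before \eqref{eq:E}. Set
\[
A:=\sum_{\pi\text{ not close to }\id}\nu(\pi)\rho(\pi),\qquad B:=UAU^*.
\]
The matrix $A$ is Hermitian because $\nu$ is symmetric. By \eqref{eq:close}, it is within $\delta$ of $(1-\Delta_r/(4r))^T$ in operator norm. Hence $A\ge\theta Q-\delta$ and $B\ge\theta Q'-\delta$, where
\[
\theta:=\Big(1-\frac\gamma{4r}\Big)^T\ge\exp(-0.03\,c\,n^\alpha)\ge8\delta.
\]
Take $K=\lceil n^{-\alpha}\ln d\rceil$, so that $K\le2n^{-\alpha}\ln d\le2n^c$. For large $n$ we have $(2/\theta)^{4K}\le d^{c/4}$. Lemma \ref{lm:pencil} gives
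\begin{equation}\label{eq:lower}
N_\rho(r+1,\gamma/100)\le d^{c/4}\cdot\frac1d\|(AB)^K\|_{\textsc{hs}}^2.
\end{equation}

\paragraph{An upper bound.}
Let $\pi_i,\pi_i'$, for $1\le i\le2K$, be independent samples from $\nu$. Let $\xi_i=\sigma_{r+1}^{-1}$ for odd $i$, and $\xi_i=\sigma_{r+1}$ for even $i$. Define
\[
w=\pi_{2K}\xi_{2K}\cdots\pi_1\xi_1,\qquad w'=\pi'_{2K}\xi_{2K}\cdots\pi'_1\xi_1.
\]
Then $\frac1d\|(AB)^K\|_{\textsc{hs}}^2$ is the average of $\chi(w'^{-1}w)/d$ over the samples, restricted to the event that none of them is close to $\id$.

By \eqref{eq:close}, the probability that $\pi_i$ is close to $\pi_i'$ for every $i$ is at most $\delta^{2K}\le d^{-\alpha}$. Now fix samples, none close to $\id$, such that $\pi_{i_0}$ is not close to $\pi'_{i_0}$ for some $i_0$. We bound the number of vertices $x$ with $w(x)=w'(x)$, using the randomness of $\sigma_{r+1}$.

Follow the two trajectories of such a vertex $x$. Fewer than $2k_0$ values of $x$ have trajectories that stay together through $\pi_{i_0}$ and $\pi'_{i_0}$. For any other $x$, the trajectories first separate at some index $i$, where $\pi_i$ and $\pi_i'$ disagree on the current vertex. We have $i<2K$, since the endpoints agree.

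Let $v=\pi_{2K}\xi_{2K}\cdots\pi_{i+1}\xi_{i+1}$, and define $v'$ in the same way from the $\pi'$. The vertex $y=w(x)$ is then fixed by
\[
u_i:=v'\,(\pi_i'\pi_i^{-1})\,v^{-1}.
\]
Along the trajectory of $y$ under this expression, the middle constant $\pi_i'\pi_i^{-1}$ moves the current vertex. There are at most $4K$ other constants, each with fewer than $2k_0$ fixed points. So $y$ is a taut fixed point of $u_i$, apart from at most $8Kk_0$ exceptions for each $i$.

Each $u_i$ contains at most $4K$ random letters. Apply Lemma \ref{lm:closed} with $q=\lceil3\ln d\rceil$ to each of them. Except with probability at most $2Kd^{-2}\le d^{-1}$,
\[
\fix(w'^{-1}w)\le2k_0+2K(8Kk_0+96qK^2)=O(K^3\ln d)=O(n^{\alpha+4c}).
\]
For large $n$ this is at most $n^{1-5c}$, because $\alpha+4c=1-6c$. By (Q3), we then have $|\chi(w'^{-1}w)|/d\le d^{-c}$. Since $\alpha\ge c$, averaging over $\sigma_{r+1}$ gives
\[
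\EE\Big[\frac1d\|(AB)^K\|_{\textsc{hs}}^2\ \Big|\ \sigma_1,\dots,\sigma_r\Big]\le d^{-\alpha}+d^{-1}+d^{-c}\le3d^{-c}.
\]

\paragraph{Conclusion.}
By \eqref{eq:lower}, Markov's inequality and (Q4), w.h.p.\ $N_\rho(r+1,\gamma/100)\le d^{-c/2}$ for all the representations under consideration. Lemma \ref{lm:double} completes the induction step.

Each step multiplies $1-\alpha$ by $9/10$, and the $i$-th step uses $O(i)$ new generators. A given exponent $\alpha<1$ is reached after $O(\ln\frac2{1-\alpha})$ steps. This proves Proposition \ref{pr:gap}.\qed

\section{Proofs of Theorems \ref{th:cutoff} and \ref{th:reduction}}\label{sec:cutoff}

\begin{proof}[Proof of Theorem \ref{th:reduction}]
The function $\cD_k$ is non-increasing. For the lower bound, it is therefore enough to consider $t=\lfloor(1-\delta)t_\star\rfloor$ with $\delta\in(0,1)$ fixed. By (Q1), $W_t$ lies with probability $1-o(1)$ in a deterministic set of at most $e^{(1+\delta/2)ht}\le n^{(1-\delta/2)k}$ words. Since $|\Omega_k|\ge(n/2)^k$, the image of this set in $\Omega_k$ has vanishing $\pi_k$-measure. Thus $\cD_k(t)\to1$, uniformly in the environment.

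For the upper bound, let $t_0=\lceil t_\star\rceil$, and let $p$ be the law of $X_{t_0}$ given $\sigma$. Its relative entropy with respect to $\pi_k$ is
\[
D:=\ln|\Omega_k|-H_\sigma(k,t_0).
\]
By \eqref{eq:goal}, we have $\EE D=o(k\ln n)$. Choose a deterministic $b$ with $1+\EE D\ll b\ll k\ln n$.

Since $x\ln x\ge-1$, we have $\sum_yp(y)\ln_+\frac{p(y)}{\pi_k(y)}\le D+1$. So the set where $p>e^b\pi_k$ has $p$-measure at most $(D+1)/b$, which tends to $0$ in probability. Let $p'$ be the restriction of $p$ to the complement of this set. The density of $p'$ has norm at most $e^{b/2}$ in $L^2(\pi_k)$. On the event $\|P_k^N\|_0\le1-\kappa$, we obtain
\[
\cD_k\big(t_0+N\lceil b/\kappa\rceil\big)\le\frac{D+1}b+e^{b/2}(1-\kappa)^{b/\kappa}\le\frac{D+1}b+e^{-b/2}.
\]
The right-hand side tends to $0$ in probability, and $N\lceil b/\kappa\rceil=o(t_\star)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cutoff}]
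Let $r_1$ and $\gamma$ be given by Proposition \ref{pr:gap} for $\alpha=1-\varepsilon/2$, and set $r_0=r_1+1$. Let $r\ge r_0$ and $k\le n^{1-\varepsilon}$. As in Section \ref{sec:gap}, the functions on $\Omega_k$ with zero mean split into irreducible representations with $1<d\le n^k\le\exp(n^\alpha)$.

Let $\rho$ be one of them, let $f$ be a unit vector in it, and write $U_g=\rho(g^\sigma)$. Then
\[
1-\Big\|\sum_g\mu(g)U_gf\Big\|^2=\frac12\sum_{g,g'}\mu(g)\mu(g')\|U_gf-U_{g'}f\|^2
\ge\sum_{c=2}^r\mu(\la_1)\mu(\la_c)\big\|f-\rho(\sigma_1^{-1}\sigma_c)f\big\|^2.
\]
The permutations $\sigma_1^{-1}\sigma_c$, for $2\le c\le r$, are independent and uniform. By Proposition \ref{pr:gap}, w.h.p.\ the right-hand side is at least $\gamma\min_c\mu(\la_c)^2$, simultaneously for all $\rho$ and $f$. Hence $\|P_k\|_0$ is bounded away from $1$ w.h.p., and Theorem \ref{th:reduction} applies.
\end{proof}

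\end{document}
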